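\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Question}{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The tautological ring of the universal moduli space of bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U\to M_g$ be the universal moduli space of stable bundles of coprime
rank and degree. The push-forwards of all tautological classes of $U$ are
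determined in the Chow ring. They are given by Wick's rule for a Gaussian
matrix whose covariance is the diagonal of the curve. The result extends
Witten's formula for a fixed curve to families.

The theta class is shown to satisfy $\Theta^{N+1}=0$, where $N$ is the
dimension of the fiber. The analogues for $U$ of Faber's vanishing and
socle conjectures are proven in every genus and rank. The Gorenstein
property holds in genus 2 and 3 and fails in genus 25.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Tautological rings}
Faber's conjectures \cite{F} for the tautological ring $R^*(M_g)$ include
three assertions:
\begin{enumerate}
\item[(i)] the ring vanishes above codimension $g-2$ and has rank 1 in
codimension $g-2$,
\item[(ii)] the top intersection numbers obey a closed formula,
\item[(iii)] the pairing into the top group is perfect.
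\end{enumerate}
The first two are theorems, see \cite{BS,F,L}. The third fails in
genus 25 \cite{Pix}.

The same three questions can be asked for the universal moduli space
$$\rho:U=U_g(r,d)\to M_g$$
of stable bundles of coprime rank $r$ and degree $d$. The fibers have
dimension
$$N=r^2(g-1)+1 .$$
For $r=1$, the group structure is available. The theta class satisfies
$\theta^{g+1}=0$ by the Fourier theory of \cite{DM}, and the tautological
ring is studied in \cite{Y}. In higher rank, the Chow ring has been
calculated for $(g,r)=(2,2)$ by Saha \cite{Saha}. We treat all $g\geq 2$
and all $r$.

\subsection{Results}
The main result, Theorem \ref{main} of Section \ref{push}, is a formula
for the push-forward under $\rho$ of every tautological class. The formula
holds in Chow, and any number of points of the curve may be left
unintegrated. Its only inputs are the intersection numbers of the theta
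class $\Theta$ with the Pontryagin ring on a single fiber. Question (ii)
for $U$ is then reduced to the known answer for $M_g$.

Three consequences are derived in Section \ref{van}:
\begin{enumerate}
\item[$\bullet$] $\Theta^{N+1}=0$ in $A^*(U)$. More generally, the
vanishing imposed in cohomology by Bott's theorem for the isomonodromy
foliation holds in Chow.
\item[$\bullet$] $R^*(U)$ vanishes above codimension $N+g-2$ and has
rank 1 in that codimension.
\item[$\bullet$] In every rank, $R^*(U)$ is Gorenstein for $g=2,3$ and is
not Gorenstein for $g=25$.
\end{enumerate}
So the analogue of (i) is true, and the analogue of (iii) is false in
general. We do not decide (iii) for the other genera.

Theorem \ref{main} is proven in Sections \ref{jac}--\ref{pf}. We first
calculate on powers of the Jacobian. Induction on the rank, by
wall-crossing for parabolic bundles, expresses the push-forward in terms
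of this abelian calculation. The result is matched with the matrix formula
by a universal identity among diagonal classes.

\subsection{Earlier work}
For a fixed curve, the intersection numbers were found in rank 2 by
Thaddeus \cite{T1}. Witten \cite{W} derived the general formula from
two dimensional gauge theory, and Jeffrey and Kirwan \cite{JK} proved it.
The Gaussian form of Theorem \ref{main} is what Witten's path integral
suggests. For varying curves, the closest result is the formula of
\cite{MOPPZ} for the Chern character of the Verlinde bundle. It is proven
in cohomology, by the classification of semisimple field theories.

The use of wall-crossing together with the Weyl and Hecke symmetries to
determine integrals for a fixed curve is due to Szenes and Trapeznikova
\cite{ST}, see also \cite{Mor,TW}. We follow their strategy in Section
\ref{par}, including their use of a second point in rank 2. Classes on $U$
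are detected by Beauville's method \cite{B}. In Section \ref{pf}, we use a
technique of Marian, Oprea, and Pandharipande \cite{MOP}: an identity
among diagonal and cotangent classes is put in canonical form and proven
by an independence result.

\section{Classes}

\subsection{Curves}\label{curves}
We work over $\mathbb{C}$ with $g\geq 2$. Chow groups have rational
coefficients. Let $\pi:\cC\to M_g$ be the universal curve, let
$\omega=c_1(\omega_\pi)$, and let $\kappa_a=\pi_*(\omega^{a+1})$. On the
fiber power $\cC^n$, let $D_{ij}$ be the diagonal classes, with
$$D_{ii}=-\omega_i .$$
The ring $R^*(\cC^n)$ is generated by the $D_{ij}$ and the $\kappa_a$.
Push-forward along the last $m$ points is denoted by $\pi^m_*$.

By Looijenga \cite{L}, $R^k(\cC^n)$ vanishes for $k>g-2+n$ and has rank at
most 1 for $k=g-2+n$. By Faber \cite{F}, $\kappa_{g-2}\neq0$. Hence,
\begin{equation}\label{socle}
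\pi^n_*:R^{g-2+n}(\cC^n)\stackrel{\sim}{\longrightarrow}R^{g-2}(M_g)\cong\Q .
\end{equation}

\subsection{Bundles}
Let $U_n=U\times_{M_g}\cC^n$. We write $\pi$ for every projection with
curve fibers, and $\rho$ for every projection whose fibers are moduli
spaces of bundles.

A universal bundle $E$ exists after the base change $\cC\to M_g$, which is
injective on Chow groups. Without base change, $E$ is only a twisted
bundle. But a tensor power of $E$ descends after a twist, so $\ch(E)$ is
defined on $U_1$ up to twists by $A^1(U)$. Twist by a rational multiple of
$\omega$ and a class in $A^1(U)$ to obtain a character
$$\sum_{k\geq0}\frac{p_k}{k!}\in A^*(U_1),\qquad
\pi_*(p_1)=0,\quad \pi_*(\omega\,p_1)=0 .$$
The two conditions determine the $p_k$. The theta class is
$$\Theta=-\tfrac12\,\pi_*(p_2)\in A^1(U).$$
Since $\pi_*(p_1)=0$, twists by $A^1(U)$ do not affect $\Theta$. On the
fibers of $\rho$, the class $\Theta$ is a positive multiple of a
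generalized theta divisor, and is ample \cite{DN}.

The {\em tautological ring} $R^*(U)\subset A^*(U)$ is generated by the
classes
$$\pi_*(\omega^a\,p_{k_1}\cdots p_{k_l}).$$
Let $p_k(j)\in A^k(U_n)$ be the pull-back via the $j^{th}$ point. The ring
$R^*(U_n)$ is generated by $R^*(U)$, $R^*(\cC^n)$, and the $p_k(j)$.

\subsection{Invariant polynomials}
Let $\sD_n$ be the ring of polynomials $f(X_1,\ldots,X_n)$, with rational
coefficients, in $n$ matrices of size $r$ which are invariant under
\begin{enumerate}
\item[(i)] conjugation of each $X_j$ separately,
\item[(ii)] addition of the same scalar matrix to all the $X_j$.
\end{enumerate}
Such an $f$ is a polynomial in the traces $\tr X_j^k$ with $k\leq r$.
Replacing $\tr X_j^k$ by $p_k(j)$ yields a class $[f]\in R^*(U_n)$. By
(ii), twists by $A^1(U)$ do not affect $[f]$.

\begin{Lemma}\label{span}
$R^*(U_n)$ is contained in the span of the classes
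$\pi^m_*(\gamma\cdot[f])$ with $\gamma\in R^*(\cC^{n+m})$ and
$f\in\sD_{n+m}$.
\end{Lemma}

\begin{proof}
The spans are closed under products and under $\pi_*$. Since
$\pi_*(\omega p_1)=0$, we have
$$(2g-2)^k\,p_k(j)=\pi^k_*\Big(\omega_{n+1}\cdots\omega_{n+k}\cdot
\Big[\tr\prod_{i=1}^k\big(X_j-\tfrac1r\tr X_{n+i}\big)\Big]\Big).$$
So all the generators are obtained.
\end{proof}

\section{Push-forward}\label{push}

\subsection{The formula}
For $h\in\sD_1$, let
$$\langle h\rangle=\int_{U_C\times\{q\}}e^\Theta\,[h]\ \in\Q,$$
where $U_C$ is the moduli space of bundles on a fixed curve $C$ and
$q\in C$. These numbers are calculated in \cite{JK,W}. For $f\in\sD_n$,
let
$$\langle f\rangle=\langle f(X,\ldots,X)\rangle .$$
The right side makes sense if $f$ satisfies (ii) and is only invariant
under simultaneous conjugation. We extend the bracket linearly over
$R^*(\cC^n)$. Define the operator
$$\sL=\frac12\sum_{i,j=1}^nD_{ij}\sum_{a,b=1}^r
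\frac{\partial^2}{\partial(X_i)_{ab}\,\partial(X_j)_{ba}}\ .$$

\begin{Theorem}\label{main}
For all $f\in\sD_n$,
$$\rho_*\big(e^\Theta\,[f]\big)=\big\langle e^{\sL}f\big\rangle\ \in A^*(\cC^n).$$
\end{Theorem}

If $f$ is homogeneous of degree $e$, the graded pieces of the formula are
\begin{equation}\label{graded}
\frac1{k!}\,\rho_*\big(\Theta^k[f]\big)=\frac1{j!}\,\langle\sL^jf\rangle,
\qquad j=k+e-N\geq0 .
\end{equation}
By Lemma \ref{span}, the map $\rho_*$ is determined on all of $R^*(U_n)$,
and
\begin{equation}\label{taut}
\rho_*R^*(U_n)\subset R^*(\cC^n).
\end{equation}

\subsection{Kappa classes}
Let $h_1,\ldots,h_n\in\sD_1$. For a nonempty subset
$I\subset\{1,\ldots,n\}$, let $C_I(X,\epsilon)$ be the coefficient of
$\prod_{j\in I}s_j$ in the free energy
$$\epsilon\,\log\Big(\exp\big(\tfrac\epsilon2\tr\partial_X^2\big)
\exp\big(\tfrac1\epsilon\textstyle\sum_js_jh_j(X)\big)\Big).$$
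The coefficient is a sum over connected graphs with vertex set $I$. A graph
with first Betti number $b$ carries $\epsilon^b$. After expanding $e^\sL$
in graphs and collecting connected components, Theorem \ref{main} yields
$$\rho_*\Big(e^\Theta\prod_{j=1}^n\pi_*\big(\omega^{a_j}[h_j]\big)\Big)
=\sum_{\mathcal P}\Big\langle\prod_{I\in\mathcal P}
\pi_*\Big(\omega^{\sum_{j\in I}a_j}\,C_I(X,-\omega)\Big)\Big\rangle .$$
The sum is over set partitions of $\{1,\ldots,n\}$. The right side is an
explicit polynomial in the $\kappa$ classes. In codimension $g-2$, it is
evaluated by Faber's intersection formula \cite{BS,F}.

\subsection{Example}
Let $r=2$, and let $\beta=c_1(E)^2-4c_2(E)$. Thaddeus' formula \cite{T1}
for fixed determinant gives
$$\langle\beta^l\rangle=\frac{(-1)^{g-1}}2\cdot\frac{B_q(1/2)}{q!},
\qquad q=2g-2-2l,$$
where $B_q$ is the Bernoulli polynomial. The bracket vanishes for $q<0$.
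If $y$ is the difference of the eigenvalues, then $\beta=y^2$, and $e^\sL$
acts by $y^{-1}e^{-\omega\partial_y^2}y$. For $0\leq j\leq m$ and
$k=N-2m+j\geq0$, we find
$$\frac1{k!}\,\rho_*\Big(\Theta^k\cdot\pi_*(\omega^a\beta^m)\Big)=
\frac{(-1)^j(2m+1)!}{j!\,(2m+1-2j)!}\,\langle\beta^{m-j}\rangle\,\kappa_{a+j-1}.$$

\section{Vanishing}\label{van}

\subsection{The diagonal}
For $\alpha\in A^*(U_n)$ and positive integers $k_1,\ldots,k_m$, with
$m\geq0$, let
$$\alpha_{k_1,\ldots,k_m}=\rho_*\big(\alpha\cdot p_{k_1}(n+1)\cdots
p_{k_m}(n+m)\big)\ \in A^*(\cC^{n+m}).$$

\begin{Lemma}\label{detect}
If all the classes $\alpha_{k_1,\ldots,k_m}$ vanish, then $\alpha=0$.
\end{Lemma}

\begin{proof}
We follow \cite{B}. After base change, consider the complex
$R\pi_*\mathcal{H}om(E_1,E_2)$ on $U\times_{M_g}U$. It is represented by a
map of vector bundles whose ranks differ by $N-1$. By stability, the map
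fails to be injective exactly on the diagonal, which has the expected
codimension $N$. By the Porteous formula \cite[Theorem 14.4]{Ful},
$$c_N\big(-R\pi_*\mathcal{H}om(E_1,E_2)\big)$$
is a positive multiple of the class of the diagonal.

For a $K$-theory class of rank $N-1$, twisting does not change $c_N$. By
Grothendieck-Riemann-Roch, the diagonal is therefore a polynomial in the
classes $\pi_*(\omega^a\,p_k'\,p_l'')$, where the primes indicate the two
factors. The identity holds without base change by injectivity of
pull-back. The classes with $k=0$ come from the second factor. Letting the
diagonal act on $\alpha$ expresses $\alpha$ as a sum of push-forwards of
multiples of the classes $\rho^*\alpha_{k_1,\ldots,k_m}$.
\end{proof}

\subsection{The theta class}

\begin{Theorem}\label{theta}
Let $f\in\sD_n$ be homogeneous of degree $e$. If $2k+e>2N$, then
$$\Theta^k\,[f]=0\ \in A^*(U_n).$$
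In particular, $\Theta^{N+1}=0$ in $A^*(U)$.
\end{Theorem}

\begin{proof}
Let $j=k+e-N$. The hypothesis says $2j>e$. Since $\sL$ lowers degree by 2,
we have $\sL^jf=0$. By \eqref{graded}, $\rho_*(\Theta^k[f])=0$. The same
argument applies to $ff'$ for every homogeneous $f'\in\sD_{n+m}$. Lemmas
\ref{span} and \ref{detect} complete the proof.
\end{proof}

Let $T_\rho$ be the relative tangent bundle. The character of
$\mathcal{E}nd(E)$ has only even terms, so
$$\ch_{2i}(T_\rho)=\tfrac12\,\pi_*\big(\omega\cdot\ch_{2i}(\mathcal{E}nd(E))\big)$$
for $i>0$. If $P$ is a polynomial of codimension $e$ in the Pontryagin
classes of $T_\rho$, Theorem \ref{theta} implies
\begin{equation}\label{bott}
\Theta^k\cdot P=0\ \in A^*(U)\qquad\text{for}\ \ 2k+e>2N .
\end{equation}
The inequality has a topological meaning. Deformations with constant
unitary monodromy define a transversely symplectic foliation of real
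codimension $2N$, see \cite{G}. The range in \eqref{bott} is exactly the
range of Bott's vanishing \cite{Bott} for such a foliation.

\subsection{The socle}

\begin{Theorem}\label{soc}
$R^k(U)=0$ for $k>N+g-2$, and
$$\rho_*:R^{N+g-2}(U)\stackrel{\sim}{\longrightarrow}R^{g-2}(M_g)\cong\Q .$$
\end{Theorem}

\begin{proof}
Let $\alpha\in R^k(U)$. By \eqref{taut}, the class
$\alpha_{k_1,\ldots,k_m}$ lies in $R^*(\cC^m)$ and has codimension
$$k-N+\sum_ik_i\ \geq\ k-N+m .$$
If $k>N+g-2$, all these classes vanish by Looijenga's theorem. So
$\alpha=0$ by Lemma \ref{detect}.

Let $k=N+g-2$, and suppose $\rho_*\alpha=0$. Only the classes
$\alpha_{1,\ldots,1}$ with $m>0$ remain. We have
$$\pi^m_*(\alpha_{1,\ldots,1})=\rho_*\big(\alpha\cdot(\pi_*p_1)^m\big)=0 .$$
By \eqref{socle}, these classes vanish too, so $\rho_*$ is injective.
Finally, $\rho_*(\Theta^N\kappa_{g-2})\neq0$ since $\Theta$ is ample on
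the fibers.
\end{proof}

\subsection{The pairing}

\begin{Theorem}
If $R^*(\cC^n)$ is Gorenstein for all $n$, so is $R^*(U)$. If $R^*(U)$ is
Gorenstein, so is $R^*(M_g)$. In particular, for all coprime $r$ and $d$,
the ring $R^*(U_g(r,d))$ is Gorenstein for $g=2,3$ and is not Gorenstein
for $g=25$.
\end{Theorem}

\begin{proof}
Suppose $\alpha$ lies in the kernel of the pairing on $R^*(U)$. For
$\gamma\in R^*(\cC^m)$,
$$\pi^m_*(\gamma\cdot\alpha_{k_1,\ldots,k_m})=
\rho_*\Big(\alpha\cdot\pi^m_*\big(\gamma\,p_{k_1}(1)\cdots p_{k_m}(m)\big)\Big).$$
The inner push-forward lies in $R^*(U)$, since a monomial in the $D_{ij}$
is a product of disjoint small diagonals and cotangent classes. Hence,
$\alpha_{k_1,\ldots,k_m}$ lies in the kernel of the pairing on
$R^*(\cC^m)$. Lemma \ref{detect} proves the first claim.

The pull-back $\rho^*$ is injective. By \eqref{taut} and Theorem
\ref{soc}, it carries the kernel of the pairing on $R^*(M_g)$ into the
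kernel on $R^*(U)$. The second claim follows.

The rings $R^*(\cC^n)$ are Gorenstein for all $n$ in genus 2 by \cite{Tav}
and in genus 3 by \cite{PTY}. The ring $R^*(M_{25})$ is not Gorenstein by
\cite[Theorem 1.1]{Pix}.
\end{proof}

\section{Jacobians}\label{jac}

\subsection{Insertions}
We now add an auxiliary point. Over the base $B_n=\cC^{n+1}$, the
universal curve has sections $q_0,\ldots,q_n$. Let $\sigma$ be the divisor
class of $q_0$, and let $\psi=-D_{00}$. Then
$$q_j^*\sigma=D_{0j},\qquad\sigma^2=-\psi\sigma,\qquad(\omega+\sigma)\,\sigma=0 .$$

Consider the polynomial ring over $A^*(B_n)$ in free variables
$$y_1,\ldots,y_r\qquad\text{and}\qquad p_k(j),\ \ k\geq1,\ 1\leq j\leq n,$$
and set $p_0(j)=r$. For $v\in\Q^r$ with $\sum v_i=0$, define derivations
by
\begin{align*}
T\,y_i&=1, & T\,p_k(j)&=k\,p_{k-1}(j),\\
\partial_v\,y_i&=-v_i\psi, &
\partial_v\,p_k(j)&=k\,D_{0j}\textstyle\sum_iv_i\,y_i^{k-1}.
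\end{align*}
The ring of {\em insertions} is $\sP_n^r=\ker T$. Since $\partial_v$
commutes with $T$, the operators
$$\delta_v=\partial_v-v\cdot y$$
preserve $\sP^r_n$. The symmetric group $\mathbb{S}_r$ acts by permuting
the $y_i$. We view $\sD_n$ as a subring of $\sP^r_n$.

\subsection{Wick's rule}
Let $J\to B_n$ be the relative Jacobian. Let $\xi$ be the first Chern
class of the Poincar\'e bundle trivialized along $q_0$, and let
$\theta=-\frac12\pi_*(\xi^2)$. On the curve over the fiber power $J^r$,
define
$$x=(x_1,\ldots,x_r),\qquad x_i=\phi_i+\xi_i+u_i\,\sigma,$$
where the $\phi_i$ and $u_i$ are variables. Let
$$\sH=\sum_{i=1}^r\Big(\frac{\partial^2}{\partial\phi_i\,\partial u_i}
+\frac\psi2\,\frac{\partial^2}{\partial\phi_i^2}\Big).$$
For a function $G$ of $\phi$ with values in $A^*(J^r)[u]$, let
$$\sE(G)=e^{\sH}\,\rho_*\big(e^{\theta_1+\ldots+\theta_r}\,G\big)\big|_{u=0}\ .$$
The exponential series terminates since $\psi$ is nilpotent.

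\begin{Lemma}\label{wick}
Let $K$ be a polynomial in $n$ vector variables $x^{(1)},\ldots,x^{(n)}$
with gradients $\nabla_1,\ldots,\nabla_n$. Then
$$\sE\big(K(q_1^*x,\ldots,q_n^*x)\big)=
\exp\Big(\frac12\sum_{i,j=1}^nD_{ij}\,\nabla_i\cdot\nabla_j\Big)K\,
\Big|_{x^{(1)}=\ldots=x^{(n)}=\phi}\ .$$
\end{Lemma}

\begin{proof}
It is enough to treat the series $K=\exp(\sum_js_j\cdot x^{(j)})$. Both
sides then factor over the $r$ coordinates, so we may take $r=1$.

Multiplication by 2 on $J$ has degree $4^g$ and pulls $\theta$ back to
$4\theta$. Hence, $\rho_*(\theta^k)=0$ for $k\neq g$, and
$\rho_*(e^\theta)=1$. For integers $s_j$, translation by
$\oh(\sum_js_j(q_0-q_j))$ pulls $\theta$ back to
$$\theta+\sum_js_j\,q_j^*\xi-\frac12\sum_{i,j}s_is_j\,(D_{ij}-D_{0i}-D_{0j}-\psi).$$
Translation preserves $\rho_*$, so
$$\rho_*\exp\Big(\theta+\sum_js_j\,q_j^*\xi\Big)=
\exp\Big(\frac12\sum_{i,j}s_is_j\,(D_{ij}-D_{0i}-D_{0j}-\psi)\Big).$$
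Both sides are polynomial in $s$, so the identity holds formally. The
remaining factor $\exp\sum_js_j(\phi+uD_{0j})$ is an eigenvector of $\sH$
with eigenvalue $\frac12\sum_{i,j}s_is_j(D_{0i}+D_{0j}+\psi)$.
\end{proof}

\subsection{The transform}\label{trans}
Let $V(\phi)=\prod_{i<j}(\phi_i-\phi_j)$. Let $\sR_r$ be the graded
$\Q$-algebra generated by the differences $\phi_i-\phi_j$ and their
inverses. The substitutions
$$y_i\mapsto q_0^*x_i=\phi_i-u_i\psi,\qquad p_k(j)\mapsto\sum_i(q_j^*x_i)^k$$
take an insertion $F\in\sP^r_n$ to an element
$F^{ab}\in A^*(J^r)\otimes\sR_r[u]$. Define
$$\mu=V(\phi)^{1-2g}\exp\Big(-\pi_*\Big((\omega+\sigma)\log\frac{V(x)}{V(\phi)}\Big)\Big).$$
Since $(\omega+\sigma)\sigma=0$, the factor $\mu$ does not depend upon
$u$. Let
$$\sW F=\sE(\mu\,F^{ab})\ \in A^*(B_n)\otimes\sR_r .$$

\begin{Lemma}\label{prop}
For all $v$ and all $w\in\mathbb{S}_r$,
$$\sW(\delta_vF)=-(v\cdot\phi)\,\sW F,\qquad
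\sW(wF)=\mathrm{sgn}(w)\,w(\sW F).$$
\end{Lemma}

\begin{proof}
The substitutions take $\partial_v$ to $\sum_iv_i\,\partial/\partial u_i$.
The first equation follows from the commutation rule
$$e^\sH\,(\phi_i-u_i\psi)=\Big(\phi_i-u_i\psi+\frac{\partial}{\partial u_i}\Big)\,e^\sH .$$
The second holds because $\mu$ is alternating.
\end{proof}

A collection of linear maps $I:\sP^r_n\to A^*(B_n)$, one for each $n$, is
{\em Gaussian} if
$$I=Z\circ\sW$$
for a linear form $Z:\sR_r\to\Q$ which is independent of $n$ and vanishes
in sufficiently high degree. Linear combinations of Gaussian collections
are Gaussian. By Lemma \ref{prop}, so is $I\circ w$.

\begin{Lemma}\label{rules}
Let $\mathsf{a}=e_1-e_r$, and let $s\in\mathbb{S}_r$ exchange $1$ and $r$.
\begin{enumerate}
\item[(i)] Let $I_a$ be a family of collections indexed by a rational
hyperplane on which $\sum a_i$ is constant. Suppose each $I_a(F)$ is
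polynomial in $a$, with derivative $I_a(\delta_vF)$ in the direction $v$.
If $I_a$ is Gaussian at one rational point, then $Q(\partial/\partial a)I_a$
is Gaussian at every rational point, for every power series $Q$ with
rational coefficients.
\item[(ii)] If $I\circ s=-I$ and $I\circ\delta_{\mathsf a}$ is Gaussian,
then $I$ is Gaussian.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $I_b=Z\circ\sW$, then Taylor's formula and Lemma \ref{prop} give
$$Q(\partial/\partial a)\,I_a(F)=Z\big(Q(-\phi)\,e^{-(a-b)\cdot\phi}\,\sW F\big).$$
The right side is a finite sum since $Z$ vanishes in high degree. This
proves (i).

For (ii), we claim that every $F$ with $sF=-F$ lies in the image of
$\delta_{\mathsf a}$. Write $F=(y_1-y_r)G$ with $sG=G$. Then
$F+\delta_{\mathsf a}G=\partial_{\mathsf a}G$ is again anti-invariant. It
has lower degree when $y_i$ and $p_k(j)$ are given degrees 1 and $k$. The
claim follows by induction.

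Let $I\circ\delta_{\mathsf a}=Z\circ\sW$. For arbitrary $F$, write
$F-sF=\delta_{\mathsf a}G$. By Lemma \ref{prop},
$$2I(F)=Z(\sW G)=-Z\Big(\frac{\sW F+s(\sW F)}{\phi_1-\phi_r}\Big).$$
So $I$ is Gaussian.
\end{proof}

\section{Parabolic bundles}\label{par}

\subsection{Chambers}
In this section, the degree $d$ is arbitrary. Let
$H_d\subset\mathbb{R}^r$ be the hyperplane $\sum a_i=-d$. The alcove in
$H_d$ is defined by
$$a_1>a_2>\ldots>a_r>a_1-1 .$$
A {\em wall} is given by an equation $\sum_{i\in S}a_i=m$ for an integer
$m$ and a nonempty proper subset $S$. The walls divide the alcove into
{\em chambers}.

A parabolic bundle is a bundle $E$ of rank $r$ and degree $d$ with a
complete flag $F_1\subset\ldots\subset F_r$ in the fiber over $q_0$. The
line $F_i/F_{i-1}$ has weight $a_i$, so the parabolic degree is 0. For each
chamber $\fc$, the moduli space of stable parabolic bundles
$$\rho:P^\fc\to B_n$$
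is smooth and projective over $B_n$, see \cite{MY,MS}. Since scalars act
on $F_1$ with weight 1, there is a universal bundle. Let
$l_i=c_1(F_i/F_{i-1})$.

For any $a\in H_d$, not necessarily in $\fc$, define the parabolic Chern
character by
\begin{equation}\label{parch}
\sum_k\frac{p_k}{k!}=\ch(E)+\sum_{i=1}^re^{l_i}\,(e^{a_i\sigma}-1),
\qquad y_i=l_i-a_i\psi .
\end{equation}
Set $p_k(j)=q_j^*p_k$ and $\Theta=-\frac12\pi_*(p_2)$. For
$F\in\sP^r_n$, let
$$I^\fc_a(F)=\rho_*\big(e^\Theta F\big)\ \in A^*(B_n).$$
Since $TF=0$ and $\pi_*(p_1)=0$, the class $e^\Theta F$ is unchanged when
$E$ is twisted by a line bundle on $P^\fc$. The derivative of the
character \eqref{parch} with respect to $a_i$ is $\sigma e^{y_i}$. Hence,
$I^\fc_a(F)$ is a polynomial in $a$ whose derivative in the direction $v$
is $I^\fc_a(\delta_vF)$.

\begin{Proposition}\label{gauss}
$I^\fc_a$ is Gaussian for every chamber $\fc\subset H_d$ and every
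rational $a\in H_d$.
\end{Proposition}

The proof is by induction on $r$. For $r=1$, tensoring with $\oh(-dq_0)$
identifies $P^\fc$ with $J$. The class $F^{ab}$ is independent of $\phi$,
and $I^\fc_a=\sW$. In the rest of Section \ref{par}, we take $r\geq2$ and
assume the Proposition in lower rank.

\subsection{Symmetries}\label{sym}
The kernel of $E\to F_r/F_{r-1}$ is a parabolic bundle of degree $d-1$
with weights
$$h(a)=(a_r+1,a_1,\ldots,a_{r-1}).$$
This Hecke modification identifies $P^\fc$ with $P^{h(\fc)}$. It subtracts
$e^{l_r}(1-e^{-\sigma})$ from $\ch(E)$, and the new flag has classes
$l_r+\psi,l_1,\ldots,l_{r-1}$. Therefore, the $p_k$ of \eqref{parch} are
preserved and the $y_i$ are cyclically permuted. We obtain
\begin{equation}\label{hecke}
I^{h(\fc)}_{h(a)}\circ w_0=I^\fc_a
\end{equation}
for a cyclic permutation $w_0$.

Suppose $d$ is coprime to $r$. The point
$$o_d=(-d/r,\ldots,-d/r)$$
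lies on no wall, so it is in the closure of a unique chamber $\fc_d$. The
space $P^{\fc_d}$ is the flag bundle of $q_0^*E$ over the moduli of stable
bundles. Push-forward from a flag bundle is alternating in the $l_i$.
Hence,
\begin{equation}\label{weyl}
I^{\fc_d}_{wa}\circ w=\mathrm{sgn}(w)\,I^{\fc_d}_a
\qquad\text{for}\ w\in\mathbb{S}_r .
\end{equation}

\subsection{Flips}
We allow here complete flags at one or two disjoint sections. Let $P^+$
and $P^-$ be the moduli spaces on the two sides of a generic point of a
wall. A strictly semistable bundle on the wall has two stable factors $E'$
and $E''$. The factors are parameterized by a fiber product
$Y=P'\times P''$ over the base. The parabolic extension groups
$$K^+=\mathrm{Ext}^1(E'',E'),\qquad K^-=\mathrm{Ext}^1(E',E'')$$
are vector bundles on $Y$. Both have positive rank since $g\geq2$. Let
$$K=K^+\oplus(K^-)^*,\qquad e_z(K)=\sum_ic_i(K)\,z^{\mathrm{rk}K-i}.$$
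We write $\Res_z$ for the coefficient of $z^{-1}$ in the expansion at
$z=\infty$.

Let $\alpha$ be a polynomial, with coefficients from the base, in the
classes $q_j^*\ch_k(E)$, $\pi_*\ch_k(E)$, and the Chern classes of the
flag lines. Assume $\alpha$ is invariant under twists of $E$ by line
bundles on the parameter space. Let $\alpha(z)\in A^*(Y)[z]$ be the value
of $\alpha$ on $(E'\otimes e^z)\oplus E''$.

\begin{Lemma}\label{flip}
With a sign depending only upon the wall,
$$\rho^{P^+}_*(\alpha)-\rho^{P^-}_*(\alpha)=
\pm\,\rho^Y_*\,\Res_z\frac{\alpha(z)}{e_z(K)}\ .$$
\end{Lemma}

\begin{proof}
The geometry of the flip for a fixed curve is described in \cite{BH} and
\cite[Section 7]{T3}. The bundles of $P^+$ which are unstable for $P^-$
are the nonsplit extensions
$$0\to E'\otimes\oh(1)\to E\to E''\to0 .$$
They form a copy of $\mathbb{P}(K^+)$ with normal bundle
$K^-\otimes\oh(-1)$. The symmetric statement holds for $P^-$. All the
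spaces are smooth and proper over the base, so the description in families
can be checked on fibers.

Blow up $\mathbb{P}(K^+)$ in $P^+$. The exceptional divisor is
$$\iota:\mathbb{P}(K^+)\times_Y\mathbb{P}(K^-)\hookrightarrow\widetilde P .$$
Its normal class is $\nu=-h_+-h_-$, where $h_\pm$ are the hyperplane
classes. Let $\widetilde E$ be the kernel of $E\to\iota_*E''$, with the
induced flags. Over a point of the exceptional divisor, $\widetilde E$ is
the extension of $E'$ by $E''$ whose class is the normal direction, as in
\cite{T2}. The class is nonzero, so $\widetilde E$ defines a birational
morphism $\widetilde P\to P^-$.

We claim
$$\alpha(E)-\alpha(\widetilde E)=\iota_*\,
\frac{\alpha(E'e^{h_+}\oplus E'')-\alpha(E'e^{h_+}\oplus E''e^{-\nu})}{\nu},$$
where the division is of polynomials in $\nu$. The claim does not require
invariance. For the generators, it is Grothendieck-Riemann-Roch for
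$\iota$, and it passes to products by the projection formula. By
invariance, the fraction equals
$$-\frac{\alpha(h_+)-\alpha(-h_-)}{h_++h_-}\ .$$
Push-forward from $\mathbb{P}(K^\pm)$ is the residue against
$1/e_{h_\pm}(K^\pm)$. The Lemma follows from the identity
$$\Res_z\Res_w\frac{\alpha(z)-\alpha(w)}{(z-w)\,A(z)\,B(w)}=
\Res_z\frac{\alpha(z)}{A(z)B(z)}$$
for monic polynomials $A$ and $B$ of positive degree. The identity is
checked by partial fractions when the roots are distinct.
\end{proof}

\subsection{Wall terms}\label{wall}
Return to a single flag. Let $b$ be a generic rational point of the wall
associated to $S$. The factors $E'$ and $E''$ have ranks $r'=|S|$ and
$r''=r-r'$. Their weights $b'$ and $b''$ are the coordinates of $b$ inside
and outside $S$, and lie in chambers of lower rank.

Let $\mathcal H=\mathcal{H}om(E'',E')$. Each of the $r'r''$ graded pieces
of $q_0^*\mathcal H$ imposes a flag condition on exactly one of $K^+$ and
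$K^-$. By Serre duality,
$$K=R\pi_*(\mathcal H\otimes\omega_\pi)-R\pi_*\mathcal H+q_0^*\mathcal H$$
in $K$-theory. Therefore,
\begin{equation}\label{chK}
\ch(K)=\pi_*\big((\omega+\sigma)\ch(\mathcal H)\big).
\end{equation}
Since $(\omega+\sigma)\sigma=0$, we may use the parabolic Chern characters
of $E'$ and $E''$ in \eqref{chK}.

Both factors have parabolic degree 0 at $b$, so
$\Theta(z)=\Theta'+\Theta''$. Up to sign, Lemma \ref{flip} expresses the
jump of $I^\fc_b(F)$ across the wall as
\begin{equation}\label{jump}
\rho^Y_*\big(e^{\Theta'+\Theta''}\,G\big),\qquad
G=\Res_z\frac{F(z)}{e_z(K)}\ .
\end{equation}

\begin{Lemma}\label{wallterm}
As a function of $F$, the expression \eqref{jump} is Gaussian.
\end{Lemma}

\begin{proof}
Residues at infinity are invariant under shifts of $z$. So $G$ is
unchanged if $E'$ and $E''$ are twisted separately. Twist each so that its
classes $y_i$ have sum 0. The resulting classes $y_i$ and $p_k(j)$ are
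insertions of ranks $r'$ and $r''$. By \eqref{chK} and the formula
\begin{equation}\label{euler}
\frac1{e_z(K)}=z^{-\mathrm{rk}K}\exp\Big(\sum_{k\geq1}(-1)^k(k-1)!\,\ch_k(K)\,z^{-k}\Big),
\end{equation}
$G$ is a finite sum of terms $\pi^m_*(F'F'')$ with $F'\in\sP^{r'}_{n+m}$
and $F''\in\sP^{r''}_{n+m}$.

By induction, the collections at $b'$ and $b''$ are Gaussian, with forms
$Z'$ and $Z''$. A term $\pi^m_*(F'F'')$ contributes
$$\pi^m_*\big(Z'(\sW F')\cdot Z''(\sW F'')\big)$$
to \eqref{jump}. Since $\sE$ commutes with $\pi^m_*$, the total is
$$(Z'\otimes Z'')\,\sE\big(\mu'\mu''\,G^{ab}\big).$$
Here, $\mu'$ and $\mu''$ are the factors of Section \ref{trans} for the two
groups of variables $\phi'$ and $\phi''$, and $G^{ab}$ is the expression
for $G$ evaluated on the classes $x_i$.

By \eqref{chK} and \eqref{euler}, the abelian value of $1/e_z(K)$ is the
expansion of $\pm\mu/(\mu'\mu'')$ with $\phi'$ replaced by $\phi'+z$. The
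normalizing twists only shift $z$. The factors $\mu'$ and $\mu''$ are
invariant under $\phi'\mapsto\phi'+z$, and $\sE$ commutes with this
substitution. Hence, \eqref{jump} equals
$$\pm(Z'\otimes Z'')\,\Res_z\,(\sW F)(\phi'+z,\phi'').$$
The residue maps $\sR_r$ to $\sR_{r'}\otimes\sR_{r''}$ and raises degree
by 1. So the resulting form on $\sR_r$ vanishes in high degree.
\end{proof}

The alcove is convex. By Lemmas \ref{rules}(i) and \ref{wallterm},
\begin{equation}\label{diff}
I^\fc_a-I^{\fc'}_a\ \ \text{is Gaussian}
\end{equation}
for all chambers $\fc,\fc'\subset H_d$ and all rational $a\in H_d$.

\subsection{A second reflection}
Let $I_a=I^{\fc_1}_a$ for $a\in H_1$.

\begin{Lemma}\label{refl}
There is a rational point $b\in H_1$ with $b_1-b_r=1$ for which
$F\mapsto I_b(F+sF)$ is Gaussian.
\end{Lemma}

\begin{proof}
For $r\geq3$, take
$$b=h^{-2}(o_{-1})=\Big(\frac1r,\ldots,\frac1r,\frac1r-1,\frac1r-1\Big).$$
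By \eqref{hecke} and \eqref{weyl}, the collection of the chamber
$h^{-2}(\fc_{-1})$ at $b$ is alternating, so it vanishes on $F+sF$. Now
apply \eqref{diff}.

For $r=2$, take $b=h^{-1}(0,0)=(0,-1)$. The alcove in $H_0$ is a single
chamber $\fc=h(\fc_1)$. We must show that $F\mapsto I^\fc_{(0,0)}(F+sF)$
is Gaussian.

Let $B'$ be the complement of $q_0$ in the universal curve over $B_n$.
Pull-back from $B_n$ to $B'$ is injective on Chow groups. Indeed, if
$\pi^*\gamma=q_{0*}\gamma'$, then applying $\pi_*$ gives $\gamma'=0$, so
$\gamma=0$. Over $B'$, there is a second section $q'$ disjoint from $q_0$.

Consider bundles of degree 0 with flags at $q_0$ and $q'$ and with small
weights $(\epsilon,-\epsilon)$ and $(\epsilon',-\epsilon')$. Let $l_1'$
and $l_2'$ be the flag classes at $q'$. We apply Lemma \ref{flip} to the
wall $\epsilon=\epsilon'$ and the class
$$\alpha=e^\Theta\,(F+sF)\,(l_2'-l_1'),$$
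where $\Theta$ and $F$ are evaluated by \eqref{parch} at $a=(0,0)$.
\begin{enumerate}
\item[$\bullet$] For $\epsilon>\epsilon'$, the moduli space is the bundle
of flags at $q'$ over $P^\fc$. The push-forward of $\alpha$ is
$2I^\fc_{(0,0)}(F+sF)$.
\item[$\bullet$] For $\epsilon<\epsilon'$, the moduli space is a bundle of
flags at $q_0$. The push-forward vanishes since $\alpha$ is symmetric in
$l_1$ and $l_2$.
\end{enumerate}
On the wall, $K$ has the additional summand $q'^*\mathcal H$, whose Euler
class cancels $l_2'-l_1'$ up to sign. What remains is the expression
\eqref{jump} for $F+sF$ and two line bundles of degree 0. It is Gaussian
by the proof of Lemma \ref{wallterm}.
\end{proof}

\subsection{Proof of Proposition \ref{gauss}}
Let $b$ be as in Lemma \ref{refl}. Since $sb=b-\mathsf a$, equation
\eqref{weyl} gives
$$I_b(F+sF)=I_b(F)-I_{b-\mathsf a}(F).$$
So the family $I_a-I_{a-\mathsf a}$ is Gaussian at $a=b$. Let $\partial$
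be the derivative in the direction $\mathsf a$. As polynomials in $a$,
$$I_a\circ\delta_{\mathsf a}=\partial I_a=
\frac{\partial}{1-e^{-\partial}}\,(I_a-I_{a-\mathsf a}).$$
By Lemma \ref{rules}(i), $I_{o_1}\circ\delta_{\mathsf a}$ is Gaussian. By
\eqref{weyl} and Lemma \ref{rules}(ii), so is $I_{o_1}$. Lemma
\ref{rules}(i) and \eqref{diff} extend the result to all rational points
and all chambers of $H_1$. The other degrees are reached by \eqref{hecke}.
\qed

\section{Proof of Theorem \ref{main}}\label{pf}

\subsection{Removing the flag}
Let $d$ be coprime to $r$, and let $f\in\sD_n$. At the point $o_d$, the
character \eqref{parch} is $\ch(E)\,e^{-d\sigma/r}$. The character used in
Theorem \ref{main} differs by a twist with
$$\frac dr\Big(\sigma-\frac{\omega}{2g-2}\Big)$$
and a class from the moduli space. After a finite \'etale base change,
obtained by dividing a section of $J$, the displayed class is the Chern
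class of a line bundle of degree 0, up to a class from the base. Tensoring
with this line bundle is an automorphism of the moduli space. So the two
characters yield the same push-forwards.

The class $V(y)$ has degree $\pm r!$ on the fibers of the flag bundle. By
Proposition \ref{gauss}, there is a form $Z$, independent of $n$ and $f$,
satisfying
\begin{equation}\label{almost}
\rho_*\big(e^\Theta[f]\big)=Z\big(\sW(f\cdot V(y))\big)\ \in A^*(B_n).
\end{equation}

\begin{Proposition}\label{match}
Let $\Phi$ be the diagonal matrix with entries $\phi_i$. Then
$$\sW\big(f\cdot V(y)\big)=V(\phi)^{2-2g}\cdot(e^\sL f)(\Phi,\ldots,\Phi).$$
\end{Proposition}

Pull-back from $\cC^n$ to $B_n$ is injective. So \eqref{almost} and
Proposition \ref{match} prove the formula of Theorem \ref{main} with the
bracket replaced by
$$h\mapsto Z\big(V(\phi)^{2-2g}\,h(\Phi)\big).$$
The codimension 0 part of the case $n=1$ shows that this form is the
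bracket. Only Proposition \ref{match} remains to be proven.

\subsection{Expansion}
It is enough to compare values at a point $\phi^0\in\Q^r$ with distinct
coordinates. Let
$$\ell(x)=\log\frac{V(x)}{V(\phi^0)},$$
a power series in $x-\phi^0$ without constant term. In the definition of
$\mu$, the summand $\sigma$ of $\omega+\sigma$ contributes the factor
$1/V(y)^{ab}$. Therefore,
$$\mu\cdot V(y)^{ab}=V(\phi^0)^{2-2g}\exp\big(-\pi_*(\omega\,\ell(x))\big).$$
Every monomial of degree $k$ in $u$ occurs here, and in $f^{ab}$, with a
class of codimension at least $k$. So $\sE$ acts as a differential
operator of bounded order, and may be applied term by term. By Lemma
\ref{wick}, the value of $V^{2g-2}\,\sW(f\cdot V(y))$ at $\phi^0$ is
\begin{equation}\label{expand}
\sum_{m\geq0}\frac1{m!}\,\pi^m_*\Big(\prod_{j=n+1}^{n+m}D_{jj}\cdot
e^{\frac12\sum_{i,j=1}^{n+m}D_{ij}\nabla_i\cdot\nabla_j}
\Big(f\prod_{j=n+1}^{n+m}\ell(x^{(j)})\Big)\Big|_{\phi^0}\Big).
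\end{equation}
Here, $f$ is restricted to diagonal matrices. Each factor $\ell$ must be
differentiated, so only $m\leq2k$ contributes in codimension $k$. We must
show that \eqref{expand} equals the value of $e^\sL f$ at $\phi^0$.

\subsection{Canonical forms}
A monomial in the classes $D_{ij}$ on $\cC^{n+m}$ is a graph on $n+m$
vertices, with loops and multiple edges allowed. Its image under $\pi^m_*$
is a product over the connected components. A component with first Betti
number $b$ contributes
\begin{enumerate}
\item[(i)] $D_I\,(-\omega_I)^b$, if it meets $\{1,\ldots,n\}$ in a
nonempty set $I$,
\item[(ii)] $k_b=\pi_*\big((-\omega)^b\big)$, otherwise.
\end{enumerate}
Here, $D_I$ is the small diagonal of the points in $I$, and $\omega_I$ is
their common cotangent class. In \eqref{expand}, every vertex $j>n$
carries a loop, so $b\geq1$ in case (ii).

The {\em canonical form} of the push-forward is this product, regarded as
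a formal symbol. It consists of a set partition of $\{1,\ldots,n\}$, an
exponent for each part, and a monomial in free variables
$k_1,k_2,\ldots$.

Canonical forms have other evaluations. Fix variables
$\epsilon_1,\ldots,\epsilon_M$ and a map
$\lambda:\{1,\ldots,n\}\to\{1,\ldots,M\}$. Replace the curve by the finite
set $\{1,\ldots,M\}$, with the rules
$$D_{ij}\mapsto\begin{cases}\epsilon_t&\text{if }\lambda(i)=\lambda(j)=t,\\
0&\text{otherwise},\end{cases}
\qquad\qquad\pi_*\mapsto\sum_{t=1}^M\frac1{\epsilon_t}\ .$$
The sum is over the values of $\lambda$ on the point which is forgotten.
The evaluation of a push-forward depends only upon its canonical form. A
factor (i) becomes $\epsilon_t^{|I|-1+b}$ if $\lambda$ has constant value
$t$ on $I$, and 0 otherwise. A factor (ii) becomes
$\sum_t\epsilon_t^{b-1}$.

\begin{Lemma}\label{indep}
A finite linear combination of canonical forms which evaluates to 0 for
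all $M$ and $\lambda$ is 0.
\end{Lemma}

\begin{proof}
Suppose not. Choose a set partition $\mathcal P$ which occurs and has no
proper refinement which occurs. Let $\lambda$ have the parts of
$\mathcal P$ as fibers over $1,\ldots,l$. Only the terms with partition
$\mathcal P$ survive. We obtain a nontrivial polynomial relation,
independent of $M$, among
$$\epsilon_1,\ldots,\epsilon_l,\qquad k_1=M,\qquad
k_b=\sum_{t=1}^M\epsilon_t^{b-1}\ \ (b\geq2).$$
For large $M$, the variables $\epsilon_1,\ldots,\epsilon_l$ and the
finitely many $k_b$ with $b\geq2$ which appear are algebraically
independent. Since $M$ takes infinitely many values, no such relation
exists.
\end{proof}

\subsection{Matching}
We evaluate both sides on $(M,\lambda)$. Let $x_1,\ldots,x_M$ now be
vector variables, and let $X_1,\ldots,X_M$ be matrices. The sum over $m$
in \eqref{expand} produces $\exp\sum_t\ell(x_t)$. By the chain rule,
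\eqref{expand} becomes
$$\frac1{V(\phi^0)^M}\,\exp\Big(\sum_t\frac{\epsilon_t}2\,\nabla_t^2\Big)
\Big(f(x_{\lambda(1)},\ldots,x_{\lambda(n)})\prod_tV(x_t)\Big)\Big|_{\phi^0}\ .$$
Similarly, $e^\sL f$ becomes
$$\exp\Big(\sum_t\frac{\epsilon_t}2\,\tr\partial_{X_t}^2\Big)
f(X_{\lambda(1)},\ldots,X_{\lambda(n)})\,\Big|_{\phi^0}\ .$$
For a conjugation invariant polynomial $h$, Harish-Chandra's formula
\cite{HC} for the radial part of the Laplacian states
$$V\cdot\big(\tr\partial_X^2\,h\big)=\nabla^2\,(V\cdot h)$$
on diagonal matrices. Applying it for each $t$ shows that the two
evaluations agree.

By Lemma \ref{indep}, applied in each codimension, the canonical forms
agree. Hence, the classes on $\cC^n$ agree in every genus. The proofs of
Proposition \ref{match} and Theorem \ref{main} are complete. \qed

\medskip
For a compactification of $U$ over $\overline M_g$, Theorem \ref{theta}
shows that the power $\Theta^{N+1}$ of any extension of the theta class is
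supported over the boundary.

\begin{Question}
Is there a formula for this class as a sum over stable graphs?
\end{Question}

\end{document}
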